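# Five discs and an integer recursion: non-displaceable tori in $S^2\times S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Fukaya, Oh, Ohta and Ono that $S^2\times S^2$ contains a continuum of non-displaceable Lagrangian tori. The holomorphic discs are found by the argument principle. Non-displaceability then follows, without Floer homology, because $4$ is not invertible in $\mathbb Z$. The Floer cohomology statement is read off from the same discs. The method also proves a conjecture of Tonkonog and Vianna on tori in $\mathbb{CP}^2$.

## 1. Introduction

Let $X=S^2\times S^2$, each factor having area $2\pi$. Let $\Lambda_0$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb C$ and $0\le\lambda_i\to\infty$, and let $\Lambda_+$ be its maximal ideal.

**Theorem A** ([FOOO1, Theorem 1.1]). *There are Lagrangian tori $T(u)\subset X$, $0<u\le\frac12$, such that:*

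1. *$T(u)$ and $T(u')$ are not Hamiltonian isotopic for $u\ne u'$.*
2. *No $T(u)$ is displaceable by a Hamiltonian diffeomorphism, and for each $u$ there is $(\mathfrak b,b)\in H^2(X;\Lambda_+)\times H^1(T(u);\Lambda_0)$ with*
$$HF\big((T(u),(\mathfrak b,b)),(T(u),(\mathfrak b,b))\big)\cong H^*(T(u);\Lambda_0).$$
3. *The tori are pairwise disjoint.*
4. *$T(u)$ is monotone exactly when $u=\frac12$.*
5. *No symplectomorphism of $X$ takes $T(\frac12)$ to the product of the equators.*

### Previous proofs

The original proof uses toric degeneration, the potential of the non-Fano surface $F_2$, and a deformation or neck-stretching argument.

The shortest route known to me is Vianna's [Vi]. It rests on the five families of discs found by Auroux [Au] and Chekanov–Schlenk [CS]. One lists candidate homology classes by positivity of intersections, solves for the discs in each class, and checks regularity and signs. One then finds a critical point of a bulk-deformed potential and invokes the Hamiltonian invariance of bulk-deformed Floer cohomology [FOOO2].

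Chekanov and Schlenk remark that pearl homology with Novikov coefficients can also be used. They prove (5) by computing displacement energy germs.

### What is new

* **Non-displaceability follows from integrality (§4).** Counting the ends of one-dimensional moduli spaces gives a recursion with no admissible integer solution. This uses no Floer homology, bulk deformation, local system, Novikov ring or virtual chain.
* **The disc count is a single lemma (§3).** One identity excludes discs of non-positive index and classifies those of index two. One local biholomorphism gives regularity and all signs. The resulting list of discs is the known one.

Floer theory appears only in §5, where the group in (2) is computed from its definition. Its invariance is never used. A reader content to quote that invariance, as the earlier proofs do, can skip Proposition 2. No result of [FOOO1] and no published disc count for these tori is assumed.

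The moduli space in §4 is Gromov's [Gr], in the form used by Oh [Oh]. Its boundary relation is a simple case of one due to Fukaya [Fu1]. Tonkonog and Vianna [TV] used the divisibility of low-area disc counts, with $\mathbb Z/4$ and $\mathbb Z/8$ coefficients, to prove intersection results for pairs of Lagrangians. I have not seen the recursion of §4 elsewhere.

The tori $T(u)$ lie in $\mathbb C^2$, so they can also be placed in $\mathbb{CP}^2$.

**Theorem B.** *For $0<u\le\frac13$, the image of $T(u)$ under $(x,y)\mapsto[x:y:\sqrt2]$ is a non-displaceable Lagrangian torus in $\mathbb{CP}^2$.*

This is [TV, Conjecture 1.1], listed as open in [LZ]. For $u<\frac13$, Floer cohomology with degree-two bulk deformations vanishes for these tori [TV]. Theorem B is proved in §6 and is not needed for Theorem A.

## 2. The tori

Write $X=\mathbb P^1\times\mathbb P^1$, with its standard complex structure and affine coordinates $(x,y)$. On $\mathbb C^2$ we have $\omega=d\lambda$, where
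$$\lambda=\frac{|x|^2}{1+|x|^2}\,d\arg x+\frac{|y|^2}{1+|y|^2}\,d\arg y .$$

For $0<u<1$ let $\Gamma_u=\{\zeta: 2\operatorname{Re}\zeta=u(1+|\zeta|^2)\}$. These are disjoint circles in the right half-plane. On the round sphere, $\Gamma_u$ is the level $u$ of the first coordinate, so it encloses area $\pi(1-u)$.

Squaring maps $\Gamma_u$ to an analytic Jordan curve $\gamma=\gamma_u$ with both $0$ and $\infty$ outside it. As in [Au, CS], put
$$L=T(u)=\{|x|=|y|,\ xy\in\gamma\}=\{(\tau\zeta,\tau^{-1}\zeta):\zeta\in\Gamma_u,\ |\tau|=1\}.$$
These tori are pairwise disjoint, which is **(3)**. They agree with the tori of [FOOO1] in the model of [OU], although we do not need this.

The coordinates $(\zeta,\tau)$ identify $L$ with $\Gamma_u\times S^1$, and $H_1(L;\mathbb Z)$ with $\mathbb Z^2$. For a loop of class $(k,l)$, the degree of $xy$ as a map to $\gamma$ is $k$, and the winding number of $x$ about $0$ is $l$. We give $L$ the orientation and spin structure of its product framing.

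On $L$,
$$\lambda=\frac{2|\zeta|^2}{1+|\zeta|^2}\,d\arg\zeta,\qquad dx\wedge dy=\frac{d\tau}{\tau}\wedge d(\zeta^2).$$
The first form is pulled back from a curve, so it is closed and $L$ is Lagrangian.

Let $\phi$ be a smooth disc with boundary on $L$ of class $(k,l)$. Let $P$ be its intersection number with the divisor $X\setminus\mathbb C^2$. Its area and Maslov index satisfy
$$\frac{\omega(\phi)}{2\pi}=P+(1-u)k,\qquad \frac{\mu(\phi)}2=2P+k. \tag{2.1}$$
By additivity it suffices to check this for spheres, where it is clear, and for discs in $\mathbb C^2$. For these, the area is $\oint\lambda$, and $\mu/2$ is the winding number of $dx\wedge dy$ on a frame of $L$. That winding number is $k$, because the tangent of $\gamma$ turns once.

The two homomorphisms in (2.1) are proportional exactly when $u=\frac12$. This proves **(4)**.

## 3. The discs

Call a spin Lagrangian torus in a closed Kähler surface *positive* if the following hold.

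* Non-constant holomorphic spheres have $c_1\ge2$, and non-constant holomorphic discs with boundary on the torus have $\mu\ge2$.
* The discs with $\mu=2$ are regular. Evaluation at a boundary marked point makes their moduli space a finite covering of the torus, and all sheets have the same orientation sign.

A *disc through $p$* means a point of this covering over $p$.

**Lemma 1.** *The torus $T(u)$ is positive. There are five discs through each point:*

| side of $\gamma$ covered by $xy$ | $x$ has | area$/2\pi$ | boundary |
|---|---|---|---|
| inside | no zero, no pole | $1-u$ | $(1,0)$ |
| outside | no zero, no pole | $u$ | $(-1,0)$ |
| outside | one zero, no pole | $u$ | $(-1,1)$ |
| outside | no zero, one pole | $u$ | $(-1,-1)$ |
| outside | one zero, one pole | $u$ | $(-1,0)$ |

*Proof.* The condition on spheres is clear.

*Index.* A holomorphic disc is a pair $(x,y)$ of meromorphic functions on the unit disc $\mathbb D$, with $P$ poles in total. Put $f=xy$. By the argument principle, $f$ takes every value inside $\gamma$ the same number $d_{\rm in}$ of times, and every value outside $\gamma$ the same number $d_{\rm out}$ of times. Moreover $k=d_{\rm in}-d_{\rm out}$. Counting the poles of $f$ gives $d_{\rm out}\le P$. So (2.1) expresses $\mu/2$ as a sum of three non-negative integers:
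$$\mu/2=d_{\rm in}+P+(P-d_{\rm out}). \tag{3.1}$$

If $\mu\le0$, all three vanish. Then $f$ takes values in $\gamma$, so it is a non-zero constant. Hence $x$ and $y$ have no zeros or poles and have constant modulus on $\partial\mathbb D$. The disc is therefore constant.

*Classification.* If $\mu=2$, then $(d_{\rm in},d_{\rm out},P)$ is $(1,0,0)$ or $(0,1,1)$. So $f$ is a Riemann map onto one side of $\gamma$. It is unique up to reparametrisation, and it is a diffeomorphism up to the boundary because $\gamma$ is analytic.

Since $d_{\rm out}=P$, nothing cancels in the product $xy$. Thus the zeros and poles of $f$ are shared out between $x$ and $y$. The inside map has none, and the outside map has one zero and one pole. This leaves the five possibilities in the table.

Fix one of them, and take a rational function $x_0$ with exactly the prescribed zeros and poles in $\mathbb D$. Write $x=x_0e^h$ and $y=f/x$, with $h$ holomorphic. The boundary condition $|x|=|y|$ becomes
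$$\operatorname{Re}h=\tfrac12\log|f|-\log|x_0|\quad\text{on }\partial\mathbb D .$$
This Dirichlet problem has a solution $h$, unique up to an imaginary constant. So each possibility gives exactly one circle of discs $(\tau x,\tau^{-1}y)$, $|\tau|=1$. Their boundary classes follow from the argument principle, and their areas from (2.1).

*Regularity and signs.* For each family define
$$\Phi:\mathbb D\times\mathbb C^*\to X,\qquad \Phi(z,\tau)=(\tau x(z),\tau^{-1}y(z)).$$
Then $\Phi^*(dx\wedge dy)=\frac{d\tau}\tau\wedge df$. The form $df$ has no zeros. Its only possible pole is a double pole where the disc crosses $X\setminus\mathbb C^2$. This crossing is simple, and $dx\wedge dy$ also has a double pole there. Hence $\Phi$ is a local biholomorphism.

On $S^1\times S^1$, the map $\Phi$ is $S^1$-equivariant and covers the diffeomorphism $f:S^1\to\gamma$. So it is a diffeomorphism onto $L$, and each family has one disc through each point.

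The derivative of this diffeomorphism is triangular in the product framings. After replacing $\tau$ by $\tau^{-1}$ in the outside cases, it therefore preserves the framing up to homotopy.

Thus $d\Phi$ identifies the linearised Cauchy–Riemann problem of each disc, together with its boundary framing, with that of the standard disc $\mathbb D\times\{1\}$ on $S^1\times S^1\subset\mathbb C\times\mathbb C^*$. The identification respects reparametrisation and evaluation. The standard disc is regular (see [Cho]). So all our discs are regular and have the same sign as it. ∎

## 4. Non-displaceability

**Proposition 2.** *Let $L$ be a positive torus whose index-two discs have only two areas, $a<a'$. Suppose that the boundaries of the discs of area $a'$ through a point sum to $\eta\in H_1(L;\mathbb Z)$, and those of area $a$ sum to $-m\eta$ for an integer $m\ge2$. Then $L$ is non-displaceable.*

We identify $\mathbb D\setminus\{\pm1\}$ with the strip $\mathbb R\times[0,1]$ and consider discs $v$ with boundary on $L$ solving
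$$\partial_sv+J\partial_tv=\nu_r(s,t,v),\qquad r\in[0,1]. \tag{4.1}$$
Here $J$ is the complex structure, and $\nu_r$ is a path of $(s,t)$-dependent vector fields vanishing outside a fixed compact part of the strip. Every solution satisfies
$$\tfrac12\int|dv|^2=\omega(v)+\tfrac12\int|\nu_r|^2\le\omega(v)+\text{const}. \tag{4.2}$$

We use three standard facts.

* **Transversality** [Gr, MS]. For a generic path with given endpoints, the solutions $(r,v)$ with $0<r<1$ are cut out transversally. They form manifolds of dimension $\mu(v)+3$, oriented by the spin structure.
* **Compactness** ([Fr], applied to graphs). A sequence of solutions of bounded area has a subsequence converging to a solution with holomorphic disc and sphere bubbles. Total area and Maslov index are preserved.
* **Gluing** ([BC, §4], [FOOO2, §7.1 and §8.3]). An isolated transverse configuration of a regular solution and a regular disc, joined at a boundary point, is the limit of exactly one end of the corresponding one-dimensional moduli space. The sign of that end is the fibre product sign, up to a universal factor $\pm1$.

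*Proof of Proposition 2.* Suppose that the time-one map of a Hamiltonian $H$ displaces $L$.

*Step 1: an equation with no solutions of area $\le0$.* Since $L$ is displaced, there is $\epsilon>0$ such that $\int_0^1|\dot\sigma-X_{H_t}(\sigma)|^2dt\ge\epsilon$ for every path $\sigma$ from $L$ to $L$.

Let $\kappa(s)$ be a compactly supported cutoff that rises to $1$, equals $1$ on $[-R,R]$, and then falls to $0$. Put $\nu_1=\kappa(s)JX_{H_t}$. For a solution with $r=1$, integration by parts gives
$$2R\epsilon\le\int|\partial_sv|^2\le\omega(v)+2\max|H| .$$
Fix $R>\max|H|/\epsilon$. Then every solution with $r=1$ has positive area. Join $\nu_0=0$ to $\nu_1$ by a generic path.

*Step 2: the moduli spaces.* For even $j\le0$ and real $A\le0$, let $\mathcal N(j,A)$ be the space of solutions $(r,v)$ with $\mu(v)=j$ and $\omega(v)=A$. Put $\mathrm{ev}(r,v)=v(1)$.

None of these solutions has $r=1$. By positivity, those with $r=0$ are the constant maps, which are regular. So $\mathcal N(j,A)$ is a manifold of dimension $j+3$, and it is empty for $j\le-4$.

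A bubble lowers the area of the remaining solution. A disc bubble lowers its index by at least $2$, and a sphere bubble by at least $4$. Hence nothing bubbles in $\mathcal N(-2,A)$, which is therefore a closed oriented $1$-manifold. Define
$$C(A)=\mathrm{ev}_*[\mathcal N(-2,A)]\in H_1(L;\mathbb Z).$$
By (4.2), $C(A)=0$ when $A$ is sufficiently negative.

*Step 3: counting ends.* Only countably many areas occur. By Sard's theorem we can choose $p\in L$ such that, for every $A\le0$:

* $p$ is a regular value of $\mathrm{ev}$ on $\mathcal N(0,A)$;
* the curves $\mathrm{ev}(\mathcal N(-2,A))$ miss $p$ and are transverse to the boundaries of the discs through $p$.

Consider the oriented $1$-manifold $\mathrm{ev}^{-1}(p)\subset\mathcal N(0,A)$. If $A=0$, it has one boundary point, the constant map $p$ at $r=0$. Otherwise it has none.

By the index count in Step 2, each end converges to a single index-two disc $\phi$ attached to some $(r,v)\in\mathcal N(-2,A-\omega(\phi))$. Since $v(1)\ne p$, the marked point has moved onto the bubble. Thus $\phi$ is a disc through $p$ whose boundary contains $v(1)$.

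By gluing, each such configuration gives exactly one end. All discs through $p$ have the same sign. So, up to one overall sign, each end is counted by the local intersection number of $\partial\phi$ with the curve $\mathrm{ev}$. The signed count of ends and boundary points is zero, which gives
$$\eta\cdot C(A-a')-m\,\eta\cdot C(A-a)=\begin{cases}\pm1,&A=0,\\ 0,&A<0.\end{cases} \tag{4.3}$$

*Step 4: the recursion.* For $n\ge0$ define the integer $c_n=\eta\cdot C(-a-n(a'-a))$. Taking $A=-n(a'-a)$ in (4.3) gives
$$c_1=mc_0\pm1,\qquad c_{n+1}=mc_n\quad(n\ge1).$$
Since $m\ge2$, we have $c_1\ne0$. Hence $c_n\ne0$ for all $n\ge1$. But $c_n=0$ for large $n$ by Step 2, a contradiction. ∎

**Non-displaceability of $T(u)$.** For $u<\frac12$, Lemma 1 lets us apply Proposition 2 with
$$a=2\pi u,\qquad a'=2\pi(1-u),\qquad \eta=(1,0),\qquad m=4 .$$
A map displacing $T(\frac12)$ would also displace the nearby $T(u)$, so $T(\frac12)$ is non-displaceable too.

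**Proof of (1).** By (3), a Hamiltonian isotopy from $T(u)$ to $T(u')$ would displace $T(u)$. ∎

**Proof of (5).** We use a qualitative form of Chekanov's versal deformation argument [Ch]. Suppose that a symplectomorphism $\psi$ takes $T(\frac12)$ to the product of equators $E$.

Action-angle coordinates identify $(\mathbb C^*)^2\subset X$ with $E\times(-\frac12,\frac12)^2\subset T^*E$. For $u<\frac12$ close to $\frac12$, the torus $\psi(T(u))$ is the graph of a closed $1$-form. Linear interpolation between this form and its average is an exact Lagrangian isotopy. So $\psi(T(u))$ is Hamiltonian isotopic to a product of two circles of latitude.

By (4) this product is not monotone, so one of the circles is not an equator. A rotation of that factor displaces the product. This contradicts the non-displaceability of $T(u)$. ∎

## 5. The Floer cohomology

It remains to prove the isomorphism in (2). Let $w_1,w_2$ be units of $\Lambda_0$ with $w_2^2\in1+\Lambda_+$. Choose $b\in H^1(L;\Lambda_0)$ with $\exp b(k,l)=w_1^kw_2^l$. Put
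$$\mathfrak b=\log(w_2^2)\,PD[\{x=\infty\}]\in H^2(X;\Lambda_+),$$
represented by a form supported near $\{x=\infty\}$, away from $L$. A disc class $\beta$ has weight
$$\chi(\beta)=T^{\omega(\beta)/2\pi}\exp\big(\mathfrak b(\beta)+b(\partial\beta)\big).$$

In the order of the table, the five weights are $T^{1-u}w_1$ and then $T^uw_1^{-1}$ times $1,\ w_2,\ w_2,\ w_2^2$. Summing over the five discs,
$$V:=\sum\chi(\beta)\,\partial\beta=\big(T^{1-u}w_1-T^uw_1^{-1}(1+w_2)^2,\ 0\big).$$
So $V=0$ for the admissible choice
$$(w_1,w_2)=\begin{cases}(1,\,-1+T^{1/2-u}),&u<\frac12,\\ (2,\,1),&u=\frac12.\end{cases}$$

We now check that the Floer differential is contraction with $V$. We use the definition [FOOO2, §3.8] in its de Rham form [Fu2, FOOO3]. As usual, the constant term of $b$ acts as a flat line bundle. By the divisor axioms, the curvature and the differential on $\Omega^*(L)\widehat\otimes\Lambda_0$ are
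$$\mathfrak m_0=\sum_{\beta\ne0}\chi(\beta)\,\mathfrak m_{0,\beta},\qquad \mathfrak m_1=\pm d+\delta,\qquad \delta=\sum_{\beta\ne0}\chi(\beta)\,\mathfrak m_{1,\beta}.$$
Here $\mathfrak m_{j,\beta}$ has degree $2-j-\mu(\beta)$. It is defined by pull-back and push-forward over the space of stable discs of class $\beta$ with $j+1$ boundary marked points.

Since $\dim L=2$, the terms with $\mu(\beta)\ge4$ vanish for degree reasons. By Lemma 1 only the five families remain. They are regular, free of bubbles and have submersive evaluation maps, so they need no perturbation.

Hence $\mathfrak m_0$ is the constant function $\pm\sum\chi(\beta)$, and Floer cohomology is defined. Up to a sign common to the five families, $\mathfrak m_{1,\beta}$ is integration along the boundary circles of the family $\beta$. These circles fibre $L$, so on $H^*(L)$ this operator is contraction with $\partial\beta$. Thus $\delta$ induces contraction with $\pm V=0$.

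Finally, $\delta$ has positive valuation, so the homological perturbation lemma transfers $\mathfrak m_1$ to $H^*(L;\Lambda_0)$. The first term of the transferred differential is the map induced by $\delta$, which is zero. Every other term contains at least two copies of $\delta$ and a homotopy, each of degree $-1$. It has degree at most $-3$ and so vanishes on a surface.

Therefore $HF\cong H^*(L;\Lambda_0)$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Give lines in $\mathbb{CP}^2$ area $2\pi$. In the chart $[x:y:\sqrt2]$, the Fubini–Study form has primitive
$$\frac{|x|^2\,d\arg x+|y|^2\,d\arg y}{2+|x|^2+|y|^2}.$$
On $L=T(u)$ this equals $\lambda/2$, so $L$ is Lagrangian.

Let $P$ now be the intersection number with the line at infinity. For a holomorphic disc $d_{\rm out}\le2P$, and (2.1) and (3.1) become
$$\frac{\omega}{2\pi}=P+\frac{1-u}2\,k,\qquad \frac\mu2=3P+k=d_{\rm in}+P+(2P-d_{\rm out}).$$
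As before, discs with $\mu\le0$ are constant. The inside family is unchanged, with boundary $(1,0)$ and area $\pi(1-u)$.

The other index-two discs have $(d_{\rm in},d_{\rm out},P)=(0,2,1)$ and area $2\pi u$. For these, $x$ and $y$ have a common simple pole, and $f=xy$ is the double cover of the outside of $\gamma$ branched at $\infty$. So $f(z)=g(z^2)$ for a fixed Riemann map $g$ with $g(0)=\infty$. This fixes the parametrisation up to $z\mapsto-z$.

Each of the two simple zeros of $f$ belongs to $x$ or to $y$. The Dirichlet problem then gives four circles of parametrised discs, with boundaries
$$(-2,-1),\quad(-2,0),\quad(-2,0),\quad(-2,1).$$

The form $df$ has no zeros and one triple pole, matching the triple pole of $dx\wedge dy$ along the line at infinity. So each $\Phi$ is again a local biholomorphism. It restricts to a double covering $S^1\times S^1\to L$ with triangular derivative. Regularity and equality of signs follow as in Lemma 1. Spheres have $c_1\ge3$, so $L$ is positive.

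Each of the four circles contains two parametrised marked discs through a given point. The involution $z\mapsto-z$ acts freely on these eight marked discs and preserves boundary classes. So the boundaries of the outside discs through a point sum to $(-8,0)$.

For $u<\frac13$ we have $2\pi u<\pi(1-u)$, and Proposition 2 applies with $m=8$. A map displacing $T(\frac13)$ would displace the nearby tori, so the case $u=\frac13$ follows too. ∎

## References

[Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).

[BC] P. Biran, O. Cornea, *Quantum structures for Lagrangian submanifolds*, arXiv:0708.4221.

[Ch] Yu. Chekanov, *Lagrangian tori in a symplectic vector space and global symplectomorphisms*, Math. Z. 223 (1996).

[CS] Yu. Chekanov, F. Schlenk, *Notes on monotone Lagrangian twist tori*, Electron. Res. Announc. Math. Sci. 17 (2010).

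[Cho] C.-H. Cho, *Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus*, Int. Math. Res. Not. (2004).

[Fr] U. Frauenfelder, *Gromov convergence of pseudoholomorphic disks*, J. Fixed Point Theory Appl. 3 (2008).

[Fu1] K. Fukaya, *Application of Floer homology of Lagrangian submanifolds to symplectic topology*, in Morse Theoretic Methods in Nonlinear Analysis and in Symplectic Topology, Springer, 2006.

[Fu2] K. Fukaya, *Cyclic symmetry and adic convergence in Lagrangian Floer theory*, Kyoto J. Math. 50 (2010).

[FOOO1] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Toric degeneration and non-displaceable Lagrangian tori in $S^2\times S^2$*, Int. Math. Res. Not. (2012); arXiv:1002.1660.

[FOOO2] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.

[FOOO3] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory*, Mem. Amer. Math. Soc. 260 (2019).

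[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[LZ] H. Lou, S. Zhang, *Explicit Hamiltonian classification in the $F_4(0)$ toric degeneration of $\mathbb{CP}^2$*, arXiv:2608.04535.

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[Oh] Y.-G. Oh, *Gromov–Floer theory and disjunction energy of compact Lagrangian embeddings*, Math. Res. Lett. 4 (1997).

[OU] J. Oakley, M. Usher, *On certain Lagrangian submanifolds of $S^2\times S^2$ and $\mathbb{CP}^n$*, Algebr. Geom. Topol. 16 (2016).

[TV] D. Tonkonog, R. Vianna, *Low-area Floer theory and non-displaceability*, J. Symplectic Geom. 16 (2018); arXiv:1511.00891.

[Vi] R. Vianna, *Continuum families of non-displaceable Lagrangian tori in $(\mathbb{CP}^1)^{2m}$*, J. Symplectic Geom. 16 (2018); arXiv:1603.02006.
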